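\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\trdeg}{\mathrm{trdeg}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}

\title[Isogeny theorems over complete differential fields]{Isogeny theorems for $p$-adic Tate modules over complete differential fields}
\author{Claude}
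\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a curve over $\C_p$, and let $v$ be any absolute value on $F$ extending the $p$-adic one. We show that an abelian variety over $F$, with no isotrivial factor and no compact factor in its monodromy group, is determined up to geometric isogeny by the action of the inertia group at $v$ on its $p$-adic Tate module. More generally, let $L$ be a complete extension of $\Q_p$ with commuting continuous derivations. For two smooth projective varieties over $L$ with isomorphic $p$-adic cohomology, we bound from below the transcendence degree of a common field of definition. For abelian varieties with Mumford--Tate group $\mathrm{GSp}_{2g}$, this gives the exact range of transcendence degrees in which the isogeny theorem holds.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{sec:intro}

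Let $p$ be a prime, and let $L$ be an extension of $\Q_p$ which is complete for a non-archimedean absolute value extending the $p$-adic one. Write $G_L \coloneqq \Gal(\overline{L}/L)$, and let
\[
I_L \coloneqq \Gal(\overline{L}/L^{\mathrm{ur}}\overline{\Q}_p)
\]
be the \textit{geometric inertia group}. It is the usual inertia group when $L \supset \overline{\Q}_p$. We call two $\Q_p$-representations of $G_L$ \textit{inertially isomorphic} if they are isomorphic on an open subgroup of $I_L$. This article concerns the extent to which the Tate module $V_p(A)$ of an abelian variety $A$ over $L$ determines $A$ up to isogeny.

Over a finitely generated extension of $\Q$, abelian varieties with isomorphic Tate modules are isogenous by Faltings' theorem \cite{faltings}. Over a finite extension of $\Q_p$, Serre proved the same for two Tate curves \cite[Ch.~IV, A.1.4]{serre}. In general the local statement is false. Lubin and Tate \cite{lubin-tate} obtained counterexamples by moving a deformation with an automorphism of the $p$-divisible group of its special fiber. The version for homomorphisms fails even for totally degenerate reduction, by Gregory--Liedtke \cite{gregory-liedtke}.

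The construction of Lubin and Tate also works in families, but it is analytic rather than algebraic. This leaves the question whether the isogeny theorem holds over a completion of a $p$-adic function field, for abelian varieties defined over the function field itself. We know of no earlier treatment of this question. Our first result answers it, and shows that one inertia group suffices.

\begin{thm}[Corollary \ref{cor:function-field}] \label{thm:main-1}
Let $K$ be a complete algebraically closed extension of $\Q_p$, and let $F$ be the function field of a curve over $K$. Let $L$ be the completion of $F$ for any absolute value extending that of $K$. Let $A$ and $B$ be abelian varieties over $F$. Suppose that $A$ has no isotrivial factor and that its monodromy has no compact factor. Then $V_p(A_L)$ and $V_p(B_L)$ are inertially isomorphic if and only if $A$ and $B$ are isogenous over $\overline{F}$.
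\end{thm}

The hypotheses are made precise in Section \ref{sec:isogeny}. They hold, for instance, for products of non-isotrivial elliptic curves and for families with monodromy group $\mathrm{Sp}_{2g}$. There is no assumption on $p$, on $B$, or on the reduction. Isotrivial factors have to be excluded, since $I_L$ acts on their Tate modules through a finite group. There is no analogue for $V_\ell$ with $\ell \neq p$, since inertia acts trivially on $V_\ell$ in the case of good reduction.

One can ask further how transcendental a counterexample has to be. Suppose that $L$ carries commuting continuous derivations $\partial_1, \ldots, \partial_n$, and let $k \subset L$ be their common field of constants. A basic example is a complete discrete valuation field whose residue field has a finite $p$-basis, with the partial derivatives along a lifting of that basis. For a finitely generated extension $F$ of $k$ inside $L$, put
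\[
\delta(F) \coloneqq \dim_L \mathrm{Span}_L\{(\partial_1 f, \ldots, \partial_n f) \mid f \in F\} \leq \trdeg(F/k).
\]

\begin{thm}[Theorem \ref{thm:threshold}, Proposition \ref{prop:sharp}] \label{thm:main-2}
Let $A$ and $B$ be abelian varieties over $F$ such that $V_p(A_L)$ and $V_p(B_L)$ are inertially isomorphic. Suppose that $A$ has dimension $g$ and Mumford--Tate group $\mathrm{GSp}_{2g}$, and that $A_{\overline{F}}$ does not descend to $\overline{k}$. If
\[
\trdeg(F/k) < \delta(F)+\frac{g(g+1)}{2},
\]
then $A$ and $B$ are isogenous over $\overline{F}$. The bound is optimal for every $p$, every $g$, and every value $1 \leq \delta(F) \leq g(g+1)/2$.
\end{thm}

Both theorems come from a statement in arbitrary weight. Let $Y_1, Y_2$ be smooth projective varieties over $F$, and fix a degree $w$. Spreading out over a model of $F/k$ and passing to the complex numbers gives two variations of Hodge structure of weight $w$. Let $\g_1$, $\g_2$ and $\g$ be the Lie algebras of the algebraic monodromy groups of these variations and of their sum. Let $d_1$, $d_2$ and $d$ be the dimensions of the orbits of the Hodge flags under the corresponding complex groups.

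\begin{thm}[Theorem \ref{thm:general}] \label{thm:main-3}
Suppose that $H^w_{\et}(Y_{1, \overline{L}}, \Q_p)$ and $H^w_{\et}(Y_{2, \overline{L}}, \Q_p)$ are inertially isomorphic. Then
\[
\trdeg(F/k)-\delta(F) \geq d-\min(d_1, d_2).
\]
If $\trdeg(F/k) = \delta(F)$, then $\g \cong \g_1 \cong \g_2$, and the two monodromy representations are isomorphic on the non-compact part of $\g_{\R}$.
\end{thm}

In particular, $p$-adic local systems of geometric origin satisfy a principle of unique continuation (Corollary \ref{cor:continuation}). In the absence of compact factors, two of them which are isomorphic on one small polydisc are isomorphic on a finite cover of the whole base. The closest result known to us is due to Colmez--Nizio{\l}--Shao \cite[Thm.~4.9]{cns}. They show that such local systems are geometrically constant on a small disc exactly when the period maps are constant. We compare two local systems, both of which may be non-constant.

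The main step is to pass from an isomorphism of $I_L$-representations to a relation between Hodge filtrations. For a discretely valued field and the full group $G_L$, one could apply Brinon's functor $D_{\dR}$ \cite{brinon}. This is not available here, since $I_L$ does not even detect Tate twists. We instead show that the quotient of the two period matrices is horizontal for the logarithms of certain Kummer automorphisms. The technique of recovering a connection as the logarithm of a Galois action goes back to Sen. See Liu--Zhu \cite{liu-zhu} for rigid varieties, and Gao \cite{gao} and Moon \cite[Sec.~4.3]{moon} for imperfect residue fields. We apply it on a generic polydisc in the sense of Dwork, which lets us treat every $L$ at once.

The outcome is a constant matrix over $\C(\!(t)\!)$ matching the lattices attached to the two Hodge filtrations (for lattice period maps, see Howe \cite[Sec.~7.2]{howe}). This is an algebraic relation between two period maps, to which we apply the Ax--Schanuel theorem of Bakker--Tsimerman \cite{bt}. The idea of applying that theorem to relations coming from $p$-adic Hodge theory is due to Lawrence--Venkatesh \cite{lv}.

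Section \ref{sec:comparison} puts Scholze's comparison theorem in the form we need. Section \ref{sec:hodge} collects the complex Hodge theory. In Section \ref{sec:inertia}, we construct the horizontal isomorphism and prove Theorem \ref{thm:main-3}. In Section \ref{sec:isogeny}, we specialize to abelian varieties and deduce Theorems \ref{thm:main-1} and \ref{thm:main-2}.

\section{De Rham comparison over complete fields} \label{sec:comparison}

\subsection{Taylor isomorphisms}

Let $F_0$ be a finitely generated extension of $\Q$ with transcendence basis $x_1, \ldots, x_m$. Let $Y$ be a smooth projective variety over $F_0$. The space $E \coloneqq H^w_{\dR}(Y/F_0)$ carries the Hodge filtration, and the Gauss--Manin connection gives commuting operators $\nabla_l \coloneqq \nabla(\partial/\partial x_l)$ on it. We use multi-index notation throughout.

Let $R$ be a $\Q$-algebra which is $t$-adically complete for a non-zero-divisor $t \in R$. For a ring map $\lambda\colon F_0 \rightarrow R$, put
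\[
E_\lambda \coloneqq E\otimes_{F_0, \lambda} R[t^{-1}], \qquad \Lambda_\lambda \coloneqq \sum_{a \in \Z} \Fil^a E \otimes_{F_0, \lambda} t^{-a}R \subset E_\lambda.
\]
A derivation $D$ of $R$ with $D(t) = 0$ acts on $E_\lambda$ by
\[
\nabla_D(e\otimes b) = e \otimes D(b)+\sum_l \nabla_l(e)\otimes b\,D(\lambda(x_l)).
\]
If $\lambda' \equiv \lambda \pmod t$, define an $R[t^{-1}]$-linear map $\varepsilon_{\lambda', \lambda}\colon E_{\lambda'} \rightarrow E_\lambda$ by
\begin{equation} \label{eq:taylor}
\varepsilon_{\lambda', \lambda}(e\otimes 1) = \sum_\alpha \nabla^\alpha(e)\otimes \frac{(\lambda'(x)-\lambda(x))^\alpha}{\alpha!}.
\end{equation}

\begin{lem} \label{lem:taylor}
The map $\varepsilon_{\lambda', \lambda}$ is an isomorphism which commutes with $\nabla_D$ and carries $\Lambda_{\lambda'}$ onto $\Lambda_\lambda$.
\end{lem}

\begin{proof}
This map is the stratification attached to an integrable connection \cite[Sec.~2]{bo}. So it is well defined, with inverse $\varepsilon_{\lambda, \lambda'}$. Differentiating (\ref{eq:taylor}) term by term shows that it commutes with $\nabla_D$. Griffiths transversality gives $\nabla^\alpha(\Fil^a E) \subset \Fil^{a-|\alpha|}E$, and the term of index $\alpha$ is divisible by $t^{|\alpha|}$. Hence both the map and its inverse respect the lattices.
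\end{proof}

\subsection{The comparison isomorphism}

Let $\Omega$ be a complete algebraically closed extension of $\Q_p$. Let $\B^+ \coloneqq \B_{\dR}^+(\Omega)$, with its projection $\theta\colon \B^+ \rightarrow \Omega$. Fix a compatible system $\underline{\zeta} \in \mathcal{O}_\Omega^\flat$ of primitive $p$-power roots of unity. Then $t \coloneqq \log[\underline{\zeta}]$ is a uniformizer of $\B^+$, and we set $\B \coloneqq \B^+[t^{-1}]$. Fix an embedding $F_0 \subset \Omega$, and let $V \coloneqq H^w_{\et}(Y_\Omega, \Q_p)$.

\begin{prop}[cf.~{\cite[Thm.~8.8]{scholze}}] \label{prop:comparison}
For each lifting $\lambda\colon F_0 \rightarrow \B^+$ of $F_0 \subset \Omega$, there is a $\B$-linear isomorphism $c_\lambda\colon E_\lambda \rightarrow V\otimes_{\Q_p}\B$ such that:
\begin{enumerate}
\item $c_\lambda(\Lambda_\lambda) = V\otimes_{\Q_p}\B^+$.
\item $c_{\lambda'} = c_\lambda\circ\varepsilon_{\lambda', \lambda}$ for any two liftings.
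\item If $\sigma$ is an isometric automorphism of $\Omega$ fixing $F_0$, acting diagonally on $V\otimes\B$, then $\sigma(c_\lambda(e\otimes 1)) = c_{\sigma\lambda}(e\otimes 1)$ for all $e \in E$.
\end{enumerate}
\end{prop}

\begin{proof}
Replacing $x_l$ by $1+p^Nx_l$ does not change (\ref{eq:taylor}), so we may assume that $|x_l| = 1$ in $\Omega$. Spread $Y$ out to a smooth projective family over a $\Q$-variety $\mathcal{X}$ with function field $F_0$, on which the $x_l$ are \'etale coordinates. The embedding $F_0 \subset \Omega$ is an $\Omega$-valued point of the adic space of $\mathcal{X}_{\Q_p}$. Choose a connected affinoid neighborhood $\mathcal{U}$ of this point whose map to the unit torus, given by the $x_l$, is a composite of rational embeddings and finite \'etale maps. Let $\widetilde{\mathcal{U}}$ be the pointed universal pro-finite \'etale cover of $\mathcal{U}$, with Galois group $\Pi$. It is affinoid perfectoid.

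We use two results of \cite{scholze}. By \cite[Prop.~6.10]{scholze},
\[
\mathcal{O}\mathbb{B}_{\dR}^+(\widetilde{\mathcal{U}}) = \mathbb{B}_{\dR}^+(\widetilde{\mathcal{U}})[\![X_1, \ldots, X_m]\!], \qquad X_l = x_l-[x_l^\flat],
\]
with the $(t, X_1, \ldots, X_m)$-adic filtration and with $\nabla_l = \partial/\partial X_l$. By \cite[Thm.~8.8]{scholze}, the relative de Rham and \'etale cohomology of the family become isomorphic over $\mathcal{O}\mathbb{B}_{\dR}$, compatibly with filtrations and connections. Thus a section $e$ of the de Rham bundle gives a $\Pi$-invariant element
\[
P_e \in V\otimes_{\Q_p} \mathbb{B}_{\dR}^+(\widetilde{\mathcal{U}})[\![X]\!][t^{-1}], \qquad \partial P_e/\partial X_l = P_{\nabla_l e}.
\]

The base point gives a map $\mathbb{B}_{\dR}^+(\widetilde{\mathcal{U}}) \rightarrow \B^+$. It extends uniquely to a filtered ring map $\mathrm{ev}_\lambda\colon \mathcal{O}\mathbb{B}_{\dR}^+(\widetilde{\mathcal{U}}) \rightarrow \B^+$ with $x_l \mapsto \lambda(x_l)$. By \'etaleness, $\mathrm{ev}_\lambda$ agrees with $\lambda$ on regular functions on $\mathcal{X}$. Let $c_\lambda$ be the base change of the comparison isomorphism along $\mathrm{ev}_\lambda$.

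Property (1) holds because the comparison isomorphism and its inverse are filtered. Property (2) is Taylor's formula for the power series $P_e$. For (3), let $\pi \in \Pi$ be the element induced by $\sigma$. By uniqueness, $\sigma\circ\mathrm{ev}_\lambda = \mathrm{ev}_{\sigma\lambda}\circ\pi$. Now apply this to the $\pi$-invariant element $P_e$.
\end{proof}

\section{Monodromy and period maps} \label{sec:hodge}

Let $X$ be a smooth connected complex variety with a point $x_0$, and let $\mathbb{H}$ be a polarizable variation of $\Z$-Hodge structure on $X$. Let $H$ be its rational fiber at $x_0$. Let $\mathbf{G}$ be the identity component of the Zariski closure of the monodromy group in $\mathrm{GL}(H)$, and let $\g$ be its Lie algebra.

By theorems of Deligne and Andr\'e (\cite[Sec.~4.2]{deligne-hodge}, \cite[Thm.~1]{andre}), $\mathbf{G}$ is semisimple and normal in the generic Mumford--Tate group. In particular, $\g$ is a Hodge substructure of $\mathrm{End}(H)$. The $\mathbf{G}(\C)$-orbit $\check{D}$ of the Hodge flag is a projective variety of dimension
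\[
d \coloneqq \dim \g_{\C}/\Fil^0\g_{\C}.
\]
Parallel transport near $x_0$ gives a holomorphic period map $\phi$ with values in $\check{D}$. We need the following case of the Ax--Schanuel theorem.

\begin{thm}[cf.~{\cite[Thm.~1.1]{bt}}] \label{thm:ax-schanuel}
Let $Z \subset \check{D}$ be an irreducible closed subvariety. Let $W$ be an irreducible analytic germ in $X$ at $x_0$, which is Zariski dense in $X$ and satisfies $\phi(W) \subset Z$. Then
\[
\dim W \leq \dim X+\dim Z-d.
\]
\end{thm}

Indeed, the graph of $\phi|_W$ lies in a component of the intersection of $X\times Z$ with the graph of the period map. By \textit{loc.\ cit.}, a component of dimension greater than $\dim X+\dim Z-d$ projects into a proper algebraic subvariety of $X$.

Let $h \in \mathrm{End}(H_{\C})$ act by $a$ on $H^{a, b}$. Let $\g^{\mathrm{nc}}$ be the sum of the non-compact simple factors of $\g_{\R}$.

\begin{lem} \label{lem:grading}
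We can write $h = h'+h''$, where $h' \in \g_{\C}$ and $h''$ commutes with $\g$. Both $h'$ and $h''$ are semisimple with rational eigenvalues. Moreover:
\begin{enumerate}
\item The ideal of $\g_{\C}$ generated by $h'$ contains $\g^{\mathrm{nc}}$.
\item No non-zero ideal of $\g$ commutes with $h$.
\end{enumerate}
\end{lem}

\begin{proof}
The derivation $\mathrm{ad}(h)$ of $\g_{\C}$ is inner, say equal to $\mathrm{ad}(h')$. It is semisimple with integer eigenvalues, so $h'$ is semisimple with rational eigenvalues on every representation. Since $h'' \coloneqq h-h'$ commutes with $h'$, it has the same property on $H_{\C}$.

An ideal of $\g_{\R}$ which commutes with $h$ preserves both the polarization and the Hodge decomposition. So it preserves the Hodge metric, and is compact. Since $h+\overline{h}$ is a scalar, we have $\overline{h'} = -h'$. Hence the ideal generated by $h'$ is defined over $\R$. Its complement commutes with $h$, which proves (1).

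Suppose that an ideal $\mathfrak{s} \subset \g$ commutes with $h$. A finite index subgroup of the monodromy group acts on $\mathfrak{s}$, preserving a lattice and the definite Killing form. So it acts through a finite group. By Zariski density, $\mathbf{G}$ acts trivially on $\mathfrak{s}$, and therefore $\mathfrak{s} = 0$.
\end{proof}

Now let $\mathbb{H} = \mathbb{H}_1\oplus\mathbb{H}_2$, and use a subscript $j = 1, 2$ for the objects attached to $\mathbb{H}_j$. A point of $\check{D}$ is a pair of flags $(\Phi_1, \Phi_2)$. To a flag $\Phi_j$ we attach the lattice
\[
\Lambda(\Phi_j) \coloneqq \sum_b \Phi_j^b\otimes t^{-b}\C[\![t]\!] \subset H_{j, \C}(\!(t)\!).
\]
Let $s\colon H_{1, \C}(\!(t)\!) \rightarrow H_{2, \C}(\!(t)\!)$ be a $\C(\!(t)\!)$-linear isomorphism, and write $s = \sum_a s_at^{-a}$ and $s^{-1} = \sum_a s'_at^{-a}$. Define a closed subscheme $Z(s) \subset \check{D}$ by the conditions
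\begin{equation} \label{eq:Z}
s_a(\Phi_1^b) \subset \Phi_2^{a+b}, \qquad s'_a(\Phi_2^b) \subset \Phi_1^{a+b} \qquad \text{for all } a, b.
\end{equation}
These conditions say exactly that $s\Lambda(\Phi_1) = \Lambda(\Phi_2)$.

\begin{prop} \label{prop:relation}
We have $\dim Z(s) \leq \min(d_1, d_2)$. If $\dim Z(s) = d$, then the projections $\g \rightarrow \g_j$ are isomorphisms, and $H_{1, \C} \cong H_{2, \C}$ as $\g^{\mathrm{nc}}$-modules.
\end{prop}

\begin{proof}
A flag is determined by its lattice, since $\Phi_j^b = \{y \in H_{j, \C} \mid t^{-b}y \in \Lambda(\Phi_j)\}$. So both projections $Z(s) \rightarrow \check{D}_j$ are injective on points. This gives the first assertion.

Suppose that $\dim Z(s) = d$, so that $Z(s) = \check{D}$ and $d = d_1 = d_2$. The kernel $\mathfrak{s}$ of $\g \rightarrow \g_j$ is a Hodge structure of weight $0$ with
\[
\dim \mathfrak{s}_{\C}/\Fil^0\mathfrak{s}_{\C} = d-d_j = 0.
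\]
So it commutes with $h$, and it vanishes by Lemma \ref{lem:grading}(2).

Let $N \coloneqq \Hom(H_1, H_2)_{\C}$ with its Hodge filtration at $x_0$. Since (\ref{eq:Z}) holds on the whole orbit $\check{D}$, we have
\[
s_a \in N^a \coloneqq \bigcap_{\gamma \in \mathbf{G}(\C)} \gamma(\Fil^a N).
\]
The operator $h''$ commutes with $\mathbf{G}$ and with $h$, so it preserves $N^a$. Let $N^{a, b} \subset N^a$ be its eigenspace for $b \in \Q$, which is a $\g$-module. On $N^{a, b}$, the operator $h' = h-b$ has trace zero, and all of its eigenvalues are at least $a-b$. Hence $N^{a, b} = 0$ for $b < a$, and $h'$ kills $N^{a, a}$. By Lemma \ref{lem:grading}(1), $\g^{\mathrm{nc}}$ kills $N^{a, a}$.

Write $s_a = \sum_b s_{a, b}$ accordingly. After adjoining a root of $t$, we can form
\[
t^{h''}\circ s\circ t^{-h''} = \sum_{b \geq a} s_{a, b}\,t^{b-a}.
\]
This series has no pole, and its constant term commutes with $\g^{\mathrm{nc}}$. The same argument applies to $s^{-1}$, so the constant term is invertible.
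\end{proof}

\section{Inertia and the Gauss--Manin connection} \label{sec:inertia}

In this section, $L$ is a complete extension of $\Q_p$ with commuting continuous derivations $\partial_1, \ldots, \partial_n$, and $k$ is the field of constants. The $\partial_i$ are $\Q_p$-linear by continuity, hence bounded. They extend uniquely to any finite extension of $L$. The extensions commute by uniqueness, and they are bounded, as one sees by choosing a basis over $L$.

\subsection{The generic polydisc}

Let $C$ be the completion of $\overline{L}$, and let $S \coloneqq C\langle T_1, \ldots, T_n\rangle$. Let $M$ be the completion of $\mathrm{Frac}(S)$ for the Gauss norm, and let $\Omega$ be the completion of $\overline{M}$. Choose a power $\varpi$ of $p$ such that each $\varpi\partial_i$ has operator norm at most $|p|^2$. Then
\[
\tau\colon L \rightarrow S, \qquad \tau(f) = \sum_\alpha \frac{\varpi^{|\alpha|}\partial^\alpha(f)}{\alpha!}T^\alpha
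\]
is a $\Q_p$-algebra map. It satisfies $|\tau(f)-f| \leq |p||f|$, so it is an isometry. It also satisfies
\begin{equation} \label{eq:tau}
\varpi^{-1}\frac{\partial}{\partial T_i}\circ\tau = \tau\circ\partial_i.
\end{equation}
Extend $\tau$ to an embedding $\overline{L} \rightarrow \overline{M}$. This gives a map $G_M \rightarrow G_L$.

\begin{lem} \label{lem:inertia}
The image of $G_M \rightarrow G_L$ lies in $I_L$.
\end{lem}

\begin{proof}
Clearly $\tau(\overline{\Q}_p) \subset C \subset M$. Let $P$ be a monic polynomial over $\mathcal{O}_L$ with separable reduction. Then $\tau(P)$ has the same reduction as $P$, and this reduction splits over the residue field of $C$. So $\tau(P)$ splits over $M$ by Hensel's lemma. Hence $\tau(L^{\mathrm{ur}}) \subset M$.
\end{proof}

\subsection{Derivations from the Galois action}

We use the rings $\B^+ \subset \B$ attached to $\Omega$. The group $G_M$ fixes $W(\mathcal{O}_C^\flat)$ and $t$. Choose compatible $p$-power roots $\underline{T_i} \in \mathcal{O}_\Omega^\flat$ of $T_i$, and let $G_\infty \subset G_M$ be the subgroup fixing all of them.

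By the Ax--Sen--Tate theorem \cite{ax}, $\Omega^{G_\infty}$ is the completion of the field generated over $M$ by these roots. The reductions of the $T_i$ form a $p$-basis of the residue field of $M$. So the monomials
\begin{equation} \label{eq:basis}
T^\beta, \qquad \beta \in (\Z[p^{-1}]\cap[0, 1))^n,
\end{equation}
form an orthonormal basis of $\Omega^{G_\infty}$ over $M$. The group $G_M/G_\infty \cong \Z_p^n$ has generators $\gamma_1, \ldots, \gamma_n$, where $\gamma_i$ multiplies $\underline{T_i}$ by $\underline{\zeta}$ and fixes the other $\underline{T_l}$.

\begin{defn}
Let $\mathcal{A}$ be the set of $b \in (\B^+)^{G_\infty}$ such that, for each $i$, the sequence $(\gamma_i-1)^r b$ tends to $0$ in the $t$-adic topology as $r \rightarrow \infty$.
\end{defn}

\begin{lem} \label{lem:ring}
The set $\mathcal{A}$ is a $t$-adically complete $\Q$-algebra with $\mathcal{A}\cap t\B^+ = t\mathcal{A}$. Moreover:
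\begin{enumerate}
\item $(\gamma_i-1)\mathcal{A} \subset t\mathcal{A}$.
\item The operators $D_i \coloneqq (\varpi t[\underline{T_i}])^{-1}\log\gamma_i$ are commuting derivations of $\mathcal{A}$ which kill $t$.
\item $\theta(\mathcal{A}) \supset S$. If $b \in \mathcal{A}$ and $\theta(b) \in S$, then $\theta(D_ib) = \varpi^{-1}\partial\theta(b)/\partial T_i$.
\end{enumerate}
\end{lem}

\begin{proof}
The identity
\[
(\gamma_i-1)^r(bb') = \sum_{l=0}^r \binom{r}{l}(\gamma_i-1)^l(b)\cdot\gamma_i^l(\gamma_i-1)^{r-l}(b')
\]
shows that $\mathcal{A}$ is a ring. Since $t$ is invariant, $\mathcal{A}$ is closed in $\B^+$ and $\mathcal{A}\cap t\B^+ = t\mathcal{A}$. So $\mathcal{A}$ is complete. It is stable under each $\gamma_i$, and it contains $[\underline{T_i}]^{\pm 1}$.

(1) If $b \in \mathcal{A}$, then $\theta(b) \in \Omega^{G_\infty}$ is killed by a power of $\gamma_i-1$. Since $\gamma_i$ is diagonal in the basis (\ref{eq:basis}), the element $\theta(b)$ is fixed by $\gamma_i$.

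(2) By (1), the series $\log\gamma_i$ converges to a map $\mathcal{A} \rightarrow t\mathcal{A}$, and $\gamma_i^r = \exp(r\log\gamma_i)$ for all $r \geq 0$. Modulo any power of $t$, both sides of $\gamma_i^r(bb') = \gamma_i^r(b)\gamma_i^r(b')$ are polynomials in $r$. Comparing linear terms shows that $\log\gamma_i$ is a derivation. The $D_i$ commute because the $\gamma_i$ commute and $\gamma_l$ fixes $[\underline{T_i}]$ for $l \neq i$.

(3) It suffices to treat $f = \sum a_\alpha T^\alpha \in S$ with $a_\alpha \in \mathcal{O}_C$. Choose liftings $\tilde{a}_\alpha \in W(\mathcal{O}_C^\flat)$ tending to $0$ $p$-adically, and put $\tilde{f} = \sum\tilde{a}_\alpha[\underline{T}]^\alpha \in W(\mathcal{O}_\Omega^\flat)$. Writing $q = [\underline{\zeta}]$, we have
\[
(\gamma_i-1)\tilde{f} = (q-1)\sum_\alpha(1+q+\cdots+q^{\alpha_i-1})\,\tilde{a}_\alpha[\underline{T}]^\alpha.
\]
The sum on the right has the same form as $\tilde{f}$, and $q-1 \equiv t \pmod{t^2}$. So $\tilde{f} \in \mathcal{A}$, and $\theta(t^{-1}\log\gamma_i(\tilde{f})) = T_i\,\partial f/\partial T_i$. Any other lifting of $f$ to $\mathcal{A}$ differs from $\tilde{f}$ by an element of $t\mathcal{A}$, and $D_i$ preserves $t\mathcal{A}$.
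\end{proof}

\subsection{A horizontal isomorphism}

Let $F_0 \subset L$ be finitely generated over $\Q$, and let $Y_1, Y_2$ be smooth projective over $F_0$. Put
\[
E_j \coloneqq H^w_{\dR}(Y_j/F_0), \qquad V_j \coloneqq H^w_{\et}(Y_{j, \overline{L}}, \Q_p).
\]
Let $u = (u_1, \ldots, u_n)$ be formal variables, and consider the Taylor map
\[
\xi\colon F_0 \rightarrow \Omega[\![u]\!], \qquad \xi(f) = \sum_\alpha\frac{\tau(\partial^\alpha f)}{\alpha!}u^\alpha.
\]
We view $\xi$ as a map to $\Omega[\![u]\!][\![t]\!]$, so that $E_{j, \xi}$ and $\Lambda_{j, \xi}$ are defined.

\begin{prop} \label{prop:horizontal}
Suppose that $V_1 \cong V_2$ as representations of $I_L$. Then there is an $\Omega[\![u]\!](\!(t)\!)$-linear isomorphism $s\colon E_{1, \xi} \rightarrow E_{2, \xi}$ which commutes with each $\nabla_{\partial/\partial u_i}$ and satisfies $s(\Lambda_{1, \xi}) = \Lambda_{2, \xi}$.
\end{prop}

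\begin{proof}
Embed $F_0$ in $\Omega$ by $\tau$. Since $F_0$ is formally smooth over $\Q$, Lemma \ref{lem:ring} shows that $\tau\colon F_0 \rightarrow S \subset \mathcal{A}/t\mathcal{A}$ lifts to a ring map $\lambda\colon F_0 \rightarrow \mathcal{A}$.

By Lemma \ref{lem:inertia}, we can choose bases of $V_1$ and $V_2$ in which $G_M$ acts by the same matrices $\rho(\sigma)$. Choose $F_0$-bases of $E_1$ and $E_2$ adapted to the filtrations. Let $P_j$ be the matrix of $c_\lambda$ for $Y_j$, and let $Q_j(\sigma)$ be the matrix of $\varepsilon_{\sigma\lambda, \lambda}$. Proposition \ref{prop:comparison} gives
\[
\rho(\sigma)\,\sigma(P_j) = P_jQ_j(\sigma), \qquad \sigma \in G_M.
\]
So the matrix $\Sigma \coloneqq P_2^{-1}P_1$ over $\B$ satisfies
\begin{equation} \label{eq:cocycle}
Q_2(\sigma)\,\sigma(\Sigma) = \Sigma\,Q_1(\sigma).
\end{equation}

We first show that $\Sigma$ has entries in $\mathcal{A}[t^{-1}]$. If $\sigma \in G_\infty$, then $\sigma\lambda = \lambda$ and $Q_j(\sigma) = 1$. So $\Sigma$ is fixed by $G_\infty$. By (\ref{eq:taylor}) and Lemma \ref{lem:ring}(1), the matrix $Q_j(\gamma_i)$ has entries in $\mathcal{A}$ and is congruent to $1$ modulo $t$. Let $\mathcal{N} \subset \B^{G_\infty}$ be the $\mathcal{A}$-module generated by the entries of $\Sigma$. Then (\ref{eq:cocycle}) and Lemma \ref{lem:ring}(1) give $(\gamma_i-1)\mathcal{N} \subset t\mathcal{N}$. If $a$ is so large that $t^a\mathcal{N} \subset \B^+$, it follows that $t^a\mathcal{N} \subset \mathcal{A}$.

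The same holds for $\Sigma^{-1}$. So $\Sigma$ defines an isomorphism $E_{1, \lambda} \rightarrow E_{2, \lambda}$ over $\mathcal{A}[t^{-1}]$. It matches the lattices over $\B^+$ by Proposition \ref{prop:comparison}(1). Since $\mathcal{A}[t^{-1}]\cap\B^+ = \mathcal{A}$, it matches them over $\mathcal{A}$.

Next we show that this isomorphism is horizontal. Take $\sigma = \gamma_i^r$ in (\ref{eq:cocycle}), and put $D = \log\gamma_i$. Modulo any power of $t$, both sides are polynomials in $r$. The linear term of $\gamma_i^r(\Sigma)$ is $D(\Sigma)$. By (\ref{eq:taylor}), the linear term of $Q_j(\gamma_i^r)$ is the connection matrix $\Gamma_j$ of $\nabla_D$ in the chosen basis of $E_{j, \lambda}$. Hence
\[
D(\Sigma)+\Gamma_2\Sigma = \Sigma\Gamma_1.
\]
Dividing by $\varpi t[\underline{T_i}]$, we see that $\Sigma$ commutes with $\nabla_{D_i}$.

Finally, choose a coefficient field to identify $\B^+$ with $\Omega[\![t]\!]$. No compatibility with the $p$-adic topology or the Galois action is required. The ring map
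\[
\mathcal{T}\colon \mathcal{A} \rightarrow \B^+[\![u]\!] = \Omega[\![u]\!][\![t]\!], \qquad b \mapsto \sum_\alpha\frac{D_1^{\alpha_1}\cdots D_n^{\alpha_n}(b)}{\alpha!}u^\alpha
\]
fixes $t$ and intertwines $D_i$ with $\partial/\partial u_i$. So $\mathcal{T}(\Sigma)$ is a horizontal isomorphism $E_{1, \mathcal{T}\lambda} \rightarrow E_{2, \mathcal{T}\lambda}$ matching the lattices. By Lemma \ref{lem:ring}(3) and (\ref{eq:tau}), we have $\mathcal{T}\lambda \equiv \xi \pmod t$. By Lemma \ref{lem:taylor}, the map
\[
s \coloneqq \varepsilon_{\mathcal{T}\lambda, \xi}\circ\mathcal{T}(\Sigma)\circ\varepsilon_{\xi, \mathcal{T}\lambda}
\]
has the required properties.
\end{proof}

\subsection{The transcendence inequality} \label{sec:inequality}

Let $F \subset L$ be finitely generated over $k$, and let $Y_1, Y_2$ be smooth projective over $F$. Since $k$ is algebraically closed in $L$, we have $F = k(X)$ for a smooth affine geometrically connected $k$-variety $X$. After shrinking $X$, each $Y_j$ extends to a smooth projective family over $X$.

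These families descend to a model $X_0$ of $X$ over a finitely generated subfield $k_0 \subset k$. Fix any embedding $k_0 \subset \C$. The cohomology in degree $w$, modulo torsion, gives polarizable variations $\mathbb{H}_1$ and $\mathbb{H}_2$ on $X_{0, \C}$. We use the notation of Section \ref{sec:hodge} for $\mathbb{H} = \mathbb{H}_1\oplus\mathbb{H}_2$.

\begin{thm} \label{thm:general}
Suppose that $H^w_{\et}(Y_{1, \overline{L}}, \Q_p)$ and $H^w_{\et}(Y_{2, \overline{L}}, \Q_p)$ are inertially isomorphic.
\begin{enumerate}
\item We have $\trdeg(F/k)-\delta(F) \geq d-\min(d_1, d_2)$.
\item If $\trdeg(F/k) = \delta(F)$, then the projections $\g \rightarrow \g_j$ are isomorphisms, and $H_{1, \C} \cong H_{2, \C}$ as $\g^{\mathrm{nc}}$-modules.
\item If in addition $\g_{1, \R}$ has no compact factor, then the $\Q$-local systems underlying $\mathbb{H}_1$ and $\mathbb{H}_2$ are isomorphic on a finite \'etale cover of $X_{0, \C}$.
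\end{enumerate}
\end{thm}

\begin{proof}
Put $F_0 = k_0(X_0) \subset F$ and $\delta = \delta(F)$. There is a finite extension $L'/L$ such that the two representations are isomorphic on $I_{L'}$. Apply Proposition \ref{prop:horizontal} over $L'$, and let $\xi$ and $s$ be as there. The map $\xi$ is constant on $k_0$. So the operators $\nabla_{\partial/\partial u_i}$ are pulled back from the Gauss--Manin connections relative to $k_0$.

Let $f_1, \ldots, f_r \in F_0$ be linearly independent over $k_0$. They are linearly independent over $k$, since $F = k(X_{0, k})$. By the Wronskian criterion, the matrix $(\partial^\alpha f_l)_{\alpha, l}$ has rank $r$. Hence the series $\xi(f_l)$ are linearly independent over any field containing their coefficients.

The coefficients of the series in $\xi(F_0)$ and of the matrices of $s^{\pm 1}$ generate a countable subfield of $\Omega$. Embed it in $\C$ compatibly with $k_0 \subset \C$. We may then regard $\xi$ as a formal germ
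\[
\xi\colon \mathrm{Spf}\,\C[\![u]\!] \rightarrow X_{0, \C},
\]
centered at a point which we take as $x_0$. By the previous paragraph, it kills no non-zero regular function on $X_{0, \C}$. Its differential at the origin has rank $\delta$, since $F$ is generated by $F_0$ and $k$.

The kernel of $\mathcal{O}^{\mathrm{an}}_{X_{0, \C}, x_0} \rightarrow \C[\![u]\!]$ is a prime ideal. Let $W$ be the irreducible analytic germ which it defines. Then $W$ is Zariski dense in $X_{0, \C}$. Restricting $\xi$ to a suitable linear subspace shows that the completed local ring of $W$ surjects onto a power series ring in $\delta$ variables. So $\dim W \geq \delta$.

Parallel transport identifies $E_j\otimes_{F_0, \xi}\C[\![u]\!]$ with $H_{j, \C}[\![u]\!]$, equipped with the trivial connection and the flag $\phi_j\circ\xi$. Since $s$ is horizontal, it becomes independent of $u$. That is, $s$ is an isomorphism $H_{1, \C}(\!(t)\!) \rightarrow H_{2, \C}(\!(t)\!)$. The equality $s(\Lambda_{1, \xi}) = \Lambda_{2, \xi}$ says that $\phi\circ\xi$ satisfies (\ref{eq:Z}). Hence $\phi(W)$ lies in an irreducible component of $Z(s)$. Theorem \ref{thm:ax-schanuel} gives
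\[
\delta \leq \dim X+\dim Z(s)-d.
\]
Now (1) and (2) follow from Proposition \ref{prop:relation}.

In case (3), we have $\g^{\mathrm{nc}} = \g_{\R}$. So the $\g$-modules $H_1$ and $H_2$ are isomorphic over $\C$, and hence over $\Q$. Such an isomorphism commutes with $\mathbf{G}$, which contains a finite index subgroup of the monodromy group.
\end{proof}

\begin{rem} \label{rem:towers}
In case (2), the Zariski closure of the monodromy group of $\mathbb{H}$ maps with finite kernel to that of each $\mathbb{H}_j$. So for every prime $\ell$, the kernels of the actions of $\Gal(\overline{F}/F\overline{k})$ on $H^w_{\et}(Y_{1, \overline{F}}, \Q_\ell)$ and $H^w_{\et}(Y_{2, \overline{F}}, \Q_\ell)$ are commensurable. This needs no hypothesis on compact factors.
\end{rem}

\section{Isogenies of abelian varieties} \label{sec:isogeny}

We keep the notation of Section \ref{sec:inequality}. For abelian varieties $A$ and $B$ over $F$, we take $Y_1 = A$, $Y_2 = B$ and $w = 1$. The cohomology groups are then dual to the Tate modules.

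We say that the monodromy of $A$ has \textit{no compact factor} if $\g_{1, \R}$ has none, for some choice of $k_0 \subset \C$. We say that $A$ has \textit{no isotrivial factor} if no non-zero isogeny factor of $A_{\overline{F}}$ descends to $\overline{k}$. By the theorem of the fixed part, this means that $H_1^{\g_1} = 0$.

An isomorphism $\mathbb{H}_{1, \Q} \cong \mathbb{H}_{2, \Q}$ of variations of Hodge structure on a finite \'etale cover of $X_{0, \C}$ comes from a quasi-isogeny of abelian schemes \cite[4.4.3]{deligne-hodge}. Homomorphisms of abelian varieties are unchanged by extension of algebraically closed fields. So if such an isomorphism exists, then $A$ and $B$ are isogenous over $\overline{F}$.

\subsection{Isogeny theorems}

\begin{thm} \label{thm:isogeny}
Suppose that $\trdeg(F/k) = \delta(F)$, that $A$ has no isotrivial factor, and that the monodromy of $A$ has no compact factor. If $V_p(A_L)$ and $V_p(B_L)$ are inertially isomorphic, then $A$ and $B$ are isogenous over $\overline{F}$.
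\end{thm}

\begin{proof}
By Theorem \ref{thm:general}, we have $\g \cong \g_1$, and $\Hom_{\g}(H_1, H_2)$ contains an isomorphism. By the theorem of the fixed part, this space underlies a constant subvariation on a finite cover. It suffices to show that it has type $(0, 0)$.

Let $\psi \in \Hom_{\g}(H_1, H_2)_{\C}$ have type $(1, -1)$. Then $\psi$ kills $H_1^{1, 0}$, so $h$ acts by zero on the $\g$-module $H_{1, \C}/\ker\psi$. The image of $h'$ is therefore central in the image of $\g_{\C}$, so it vanishes. By Lemma \ref{lem:grading}(1), $\g$ acts trivially on $H_{1, \C}/\ker\psi$. Since $H_1^{\g} = 0$ and $\g$ is semisimple, we get $\psi = 0$. The component of type $(-1, 1)$ vanishes by conjugation.
\end{proof}

By \cite{deligne-absolute}, the condition that $A$ has Mumford--Tate group $\mathrm{GSp}_{2g}$ does not depend on the complex embedding of a field of definition.

\begin{thm} \label{thm:threshold}
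Suppose that $A$ has dimension $g$ and Mumford--Tate group $\mathrm{GSp}_{2g}$, and that $A_{\overline{F}}$ does not descend to $\overline{k}$. If $V_p(A_L)$ and $V_p(B_L)$ are inertially isomorphic, then either $A$ and $B$ are isogenous over $\overline{F}$, or
\[
\trdeg(F/k) \geq \delta(F)+\frac{g(g+1)}{2}.
\]
\end{thm}

\begin{proof}
The generic Mumford--Tate group of $\mathbb{H}_1$ is $\mathrm{GSp}_{2g}$. Since the family is not isotrivial, $\g_1 \neq 0$. By normality, $\g_1 = \mathfrak{sp}_{2g}$. So $\check{D}_1$ is the Lagrangian Grassmannian, and $d_1 = g(g+1)/2$. Write $\g = \mathfrak{sp}_{2g}\oplus\mathfrak{s}$, where $\mathfrak{s}$ is the kernel of $\g \rightarrow \g_1$.

If $\mathfrak{sp}_{2g}$ acts trivially on $H_2$, then $\g = \g_1\oplus\g_2$ and $d-d_2 = d_1$. The inequality then follows from Theorem \ref{thm:general}(1).

Otherwise, $H_2$ is a non-trivial $\mathfrak{sp}_{2g}$-module of dimension $2g$, so it is the standard one. By Schur's lemma, the semisimple algebra $\mathfrak{s}$ acts trivially on $H_2$, and so $\mathfrak{s} = 0$. Then $\Hom_{\g}(H_1, H_2)$ is a line spanned by an isomorphism. A Hodge structure of rank $1$ and weight $0$ has type $(0, 0)$, so $A$ and $B$ are isogenous over $\overline{F}$.
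\end{proof}

\subsection{Function fields}

Let $K$ be a complete algebraically closed extension of $\Q_p$, and let $F$ now be the function field of a $K$-variety of dimension $n$. Fix an absolute value on $F$ extending that of $K$, with completion $L$. The absolute value is \textit{Abhyankar} if the rational rank of $|F^\times|/|K^\times|$ and the transcendence degree of the residue field extension add up to $n$.

\begin{lem} \label{lem:function-field}
Suppose that $n = 1$, or that the absolute value is Abhyankar. Then $L$ carries commuting continuous derivations $\partial_1, \ldots, \partial_n$ whose field of constants $k$ contains $K$ and is linearly disjoint from $F$ over $K$. Moreover, $\trdeg(Fk/k) = \delta(Fk) = n$.
\end{lem}

\begin{proof}
We first find a transcendence basis $z_1, \ldots, z_n$ of $F/K$ such that the $\partial_i = \partial/\partial z_i$ are bounded on $K(z_1, \ldots, z_n)$.

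If $n = 1$, take any $z \in F\smallsetminus K$. Since $K$ is closed in $L$, we have $\inf_{a \in K}|z-a| > 0$. For non-zero $f \in K(z)$, the quotient $f'/f$ is a sum of terms $\pm(z-a)^{-1}$. So it is bounded independently of $f$.

In the Abhyankar case, choose the $z_i$ so that some of them give a basis of $(|F^\times|/|K^\times|)\otimes\Q$ and the others lift a residual transcendence basis. Then $|\sum a_\alpha z^\alpha| = \max|a_\alpha z^\alpha|$. So $|z_i\partial_if| \leq |f|$ for polynomials, and hence for rational functions.

The $\partial_i$ extend to the completion of $K(z_1, \ldots, z_n)$, and then to its finite extension $L$. They preserve $F$, and their constants in $F$ form the field $K$. Linear disjointness follows from the Wronskian criterion. The last assertion holds because $(\partial_iz_l)$ is the identity matrix.
\end{proof}

By linear disjointness, passing from $F/K$ to $Fk/k$ changes neither the monodromy nor the isotrivial factors. So Theorem \ref{thm:isogeny} gives the following, the converse implication being clear.

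\begin{cor} \label{cor:function-field}
Suppose that $n = 1$, or that the absolute value is Abhyankar. Let $A$ and $B$ be abelian varieties over $F$. Suppose that $A$ has no isotrivial factor and that its monodromy has no compact factor. Then $V_p(A_L)$ and $V_p(B_L)$ are inertially isomorphic if and only if $A$ and $B$ are isogenous over $\overline{F}$.
\end{cor}

\begin{cor} \label{cor:continuation}
Let $X$ be a smooth connected $K$-variety, and let $f_1, f_2$ be smooth projective families over $X$. Suppose that $R^wf_{1*}\Q_p$ and $R^wf_{2*}\Q_p$ are isomorphic on a non-empty open subspace of $X^{\mathrm{an}}$. Then the conclusion of Theorem \ref{thm:general}(2) holds. If $\g_{1, \R}$ has no compact factor, then the two local systems are isomorphic on a finite \'etale cover of $X$.
\end{cor}

\begin{proof}
The open subspace contains a small closed polydisc in algebraic \'etale coordinates. Its Gauss norm is an Abhyankar absolute value on $K(X)$, at which the two Galois representations are isomorphic. Apply Lemma \ref{lem:function-field} and Theorem \ref{thm:general}, noting that shrinking $X$ does not change the monodromy groups.
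\end{proof}

\subsection{Optimality}

Finally, we carry out the construction of Lubin--Tate \cite{lubin-tate} over an imperfect residue field.

\begin{prop} \label{prop:sharp}
Let $g \geq 1$ and $r = g(g+1)/2$, and let $1 \leq \delta \leq r$. There exist a complete discrete valuation field $L$ with derivations, a subfield $F$, and abelian varieties $A$ and $B$ satisfying all hypotheses of Theorem \ref{thm:threshold}, such that
\[
\delta(F) = \delta, \qquad \trdeg(F/k) = \delta+r,
\]
and such that $A$ and $B$ are not isogenous over $\overline{F}$. Moreover, $T_p(A_L) \cong T_p(B_L)$ as $G_L$-modules.
\end{prop}

\begin{proof}
Let $\mathcal{E}_0$ be a supersingular elliptic curve over $\overline{\mathbf{F}}_p$. Equip $\mathcal{E}_0^g$ with the product polarization and a full level structure of level at least $3$ and prime to $p$. The completed local ring of the Siegel moduli scheme at this point is
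\[
\mathcal{R} = W(\overline{\mathbf{F}}_p)[\![y_1, \ldots, y_r]\!],
\]
where we take the $y_i$ to be algebraic \'etale coordinates. Let $L$ be the completion of $\mathrm{Frac}(\mathcal{R})$ at $(p)$, with the derivations $\partial/\partial y_1, \ldots, \partial/\partial y_\delta$. Let $F_1 \subset L$ be the function field of the relevant component of the moduli scheme, and let $A$ be the universal abelian variety over $F_1$. It has Mumford--Tate group $\mathrm{GSp}_{2g}$. It does not descend to $\overline{k}$, since $y_1$ is transcendental over $k$.

Let $J$ be the group of elements of reduced norm $1$ in the quaternion order $\mathrm{End}(\mathcal{E}_0[p^\infty])$. It acts diagonally on $\mathcal{E}_0^g[p^\infty]$, preserving the polarization. By the Serre--Tate theorem \cite[Thm.~1.2.1]{katz}, $J$ acts on $\mathcal{R}$, and $(\eta^*A_L)[p^\infty] \cong A_L[p^\infty]$ for every $\eta \in J$.

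If $\eta$ acts trivially on $\mathcal{R}$, then it lifts to every deformation. In particular, it lifts to $\mathcal{E}[p^\infty]$ for a fixed lifting $\mathcal{E}$ of $\mathcal{E}_0$ to $W(\overline{\mathbf{F}}_p)$. The ring $\mathrm{End}(\mathcal{E}[p^\infty])$ acts faithfully on a Lie algebra of rank one, so it is commutative. Hence the kernel of the action lies in a one-dimensional torus of the three-dimensional group $J$, and has uncountable index.

The $\eta^*A_L$ therefore give uncountably many $L$-points of the moduli scheme. An isogeny class over $\overline{L}$ contains only countably many such points. So we can choose $\eta$ such that $B \coloneqq \eta^*A$ is not isogenous to $A$ over $\overline{L}$.

Let $F$ be the compositum of $k$, $F_1$ and $\eta(F_1)$ in $L$. Then $\delta(F) = \delta$. Since $k$ contains $W(\overline{\mathbf{F}}_p)$ and $y_{\delta+1}, \ldots, y_r$, we have $\trdeg(F/k) \leq \delta+r$. Equality holds by Theorem \ref{thm:threshold}.
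\end{proof}

\end{document}
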